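\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\GQ}{G_{\Q}}
\newcommand{\Ki}{K_\infty}
\renewcommand{\O}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\vep}{\varepsilon}
\newcommand{\NI}{\mathrm{NI}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\sel}{Sel}
\DeclareMathOperator{\Sel}{\mathfrak{Sel}}
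\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ta}{Ta}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\red}{red}

\begin{document}

\title[On anticyclotomic $\mu$-invariants]{On anticyclotomic $\mu$-invariants of modular forms of arbitrary weight and level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Consider an elliptic curve $E/\Q$, an odd prime $p$, and the anticyclotomic $\Zp$-extension $\Ki$ of an imaginary quadratic field $K$ of discriminant $-D$. For ordinary $p$, Greenberg \cite{Gr} conjectured that some curve isogenous to $E$ has vanishing $\mu$-invariant over the cyclotomic $\Zp$-extension. The same question over $\Ki$ is more tractable, thanks to Vatsal's computation of analytic $\mu$-invariants \cite{Va} and the Euler system of Bertolini--Darmon \cite{BD}.

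Building on these, Pollack and Weston \cite[Theorem 1.1]{PW} (see also \cite{KPW}) showed that the minimal Selmer group of a newform $f$ over $\Ki$ has $\mu=0$, and that the $\mu$-invariant of its Greenberg Selmer group is a sum of Tamagawa exponents. They assume that $f$ has weight two and that its level is squarefree, prime to $pD$, and divisible by an odd number of inert primes. The residual representation must be surjective and satisfy a ramification condition. Finally $p\nmid D$, and either $f$ is ordinary, or $a_p=0$ and $p$ splits in $K$ into primes that are totally ramified in $\Ki$.

Several of these assumptions have since been weakened. Ordinary forms of higher weight are treated under residual hypotheses in \cite{CH1,CH2,CKL,LPV}. Sweeting \cite{Sw} removed the ramification condition in weight two at split ordinary primes. Also in weight two, good non-ordinary primes are treated in \cite{BBL,BLV} and potentially ordinary primes in \cite{LN}. For the opposite sign there are the theorems of Cornut \cite{Co} and Howard \cite{Ho1}, the work \cite{CGLS} at split Eisenstein primes, and a conditional result of Hatley--Lei \cite{HL} for non-ordinary forms. All of these arguments restrict the type of $f$ at $p$, because they use a bounded $p$-adic $L$-function or a norm-compatible family of Heegner classes.

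Our goal is to prove the vanishing of $\mu$ with no such restriction. Let $f$ be a newform of any even weight $k\geq2$, any level $N$ and trivial character. Let $K$ be any imaginary quadratic field and $p$ any odd prime. The integers $N$, $D$ and $p$ may have common factors, and the residual representation $\bar\rho$ may be reducible. We impose one condition.
\begin{quote}
The triple $(f,K,p)$ satisfies \emph{hypothesis $\NI$} if $a_q(f)$ is a $p$-adic unit for some prime $q\nmid NDp$ that is inert in $K$.
\end{quote}
Equivalently, $\bar\rho^{\rm ss}$ is not isomorphic to its twist by the quadratic character of $K$. This is automatic if some prime factor of $D$ does not divide $Np$, as in \cite{PW}.

Let $\pi=\otimes\pi_q$ be the automorphic representation of $f$. Let $\Sigma$ be the set of primes $q\neq p$, not split in $K$, such that $\pi_q$ has no non-zero $K_q^\times$-fixed vector. We call $(f,K)$ \emph{definite} if $\#\Sigma$ is odd and \emph{indefinite} otherwise. In the setting of \cite{PW}, $\Sigma$ is the set of inert primes dividing $N$.

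Let $V$ be the self-dual Galois representation of $f$, over a $p$-adic field $F$ with integers $\O$. Put $\Gamma=\Gal(\Ki/K)$ and $\Lambda=\O[[\Gamma]]$. For a finite order character $\psi$ of $\Gamma$, let $\O_\psi$ be the ring of integers of $F_\psi=F(\psi)$ and let $V_\psi=V\otimes F_\psi$. For a $\GQ$-stable $\O_\psi$-lattice $\cT\subset V_\psi$ put $\cA=V_\psi/\cT$. Let $\Sha(\cT,\psi)$ be the Bloch--Kato Selmer group $\sel(K,\cA(\psi))$ modulo its maximal divisible subgroup, and set
$$\mu_f(\psi)=\min_{\cT}\ \frac{\len_\O\Sha(\cT,\psi)}{[\O_\psi:\O]}.$$
If $\bar\rho$ is irreducible, there is only one lattice up to scaling. For a finitely generated torsion $\Lambda$-module $M$, the ratio $\len_\O(M\otimes_\psi\O_\psi)/[\O_\psi:\O]$ tends to $\mu(M)$. The next theorem is thus a form of ``$\mu=0$'' which makes sense for every $f$.

\begin{theorem}\label{thm:main}
Assume $\NI$. In both the definite and the indefinite case,
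$$\mu_f(\psi)\longrightarrow0\qquad\text{as the order of $\psi$ tends to infinity.}$$
For all but finitely many $\psi$, the $\O_\psi$-corank of $\sel(K,\cA(\psi))$ is $0$ in the definite case and $1$ in the indefinite case.
\end{theorem}

We deduce the vanishing of $\mu$-invariants in the usual sense. Let $T\subset V$ be a stable $\O$-lattice and $A=V/T$. To each set $\Xi$ of non-negative integers we attach in Section~\ref{sec:sel} a local condition at $p$ over $\Ki$. It is generated by the Bloch--Kato conditions at the characters of order $p^i$ with $i\in\Xi$, and we write $d(\Xi)$ for its $\Lambda$-corank. It defines a minimal Selmer group $\sel^\Xi(\Ki,A)$, locally trivial away from $p$, and a Greenberg Selmer group $\Sel^\Xi(\Ki,A)$, unramified away from $p$. Suitable choices of $\Xi$ give the classical, ordinary, plus/minus and fine Selmer groups. The $\mu$-invariant of a Selmer group means that of the torsion submodule of its dual. Put $t_v(T)=\len_\O H^1_{\rm ur}(K_v,A)$.

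\begin{theorem}\label{thm:mu}
Assume $\NI$, and let $\Xi$ be any set of non-negative integers.
\begin{enumerate}
\item In the definite case $\sel^\Xi(\Ki,A)$ has corank $\max(d(\Xi)-2,0)$, and there is a stable lattice $T$ with
$$\mu\bigl(\sel^\Xi(\Ki,A)\bigr)=0.$$
If $\Xi$ is infinite, then for this lattice
$$\mu\bigl(\Sel^\Xi(\Ki,A)\bigr)=\sum_v t_v(T),$$
where $v$ runs over the primes of $K$ that divide $N$, do not divide $p$, and are not split over $\Q$.
\item In the indefinite case, if $d(\Xi)=2$, then $\sel^\Xi(\Ki,A)$ has corank one, and its $\mu$-invariant vanishes for some stable lattice $T$.
\end{enumerate}
\end{theorem}

Part (1) contains both parts of \cite[Theorem 1.1]{PW}; see Remark~\ref{rmk:examples}. It also shows, in the definite case and under $\NI$, that every elliptic curve over $\Q$ is isogenous to one whose $p^\infty$-Selmer group over $\Ki$ has $\mu=0$, whatever its reduction at $p$. The same holds for the fine Selmer group of a newform of any even weight and any slope.

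Hypothesis $\NI$ cannot simply be dropped. If $E$ has complex multiplication by $K$ and root number $-1$, and $p\geq5$ is good and split, then we are in the definite case, but the ordinary Selmer group is not cotorsion \cite{AH}. We do not treat $p=2$, and we obtain no rate of convergence in Theorem~\ref{thm:main}. When $\bar\rho$ is reducible, the lattice that we produce in Theorem~\ref{thm:main} may depend on $\psi$.

The proof rests on the equidistribution theorem of Cornut--Vatsal \cite{CV} and on the two reciprocity laws of \cite{BD} (see also \cite{Ho2}). Three further ingredients give the present generality.

The first replaces the $p$-adic $L$-function. We show that a certain $\psi$-eigenvector for the torus at $p$ has a period almost as large as its supremum norm. The passage to a highest weight vector in this step is taken from Chida--Hsieh \cite{CH2}.

The second is to raise the level at Kolyvagin primes $\ell\equiv-1$, which exist for every $\bar\rho$ and allow both Atkin--Lehner signs. Like Nekov\'a\v r \cite{Ne2}, we need no multiplicity one theorem. We let the precision tend to infinity along Sweeting's ultraprimes \cite{Sw}. That local conditions behave well in such limits was exploited by Loeffler--Zerbes and in \cite{MZ}. Here the condition at $p$ comes from a theorem of T.~Liu \cite{Liu}.

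The third is an argument with four auxiliary primes which finds the right lattice when $\bar\rho$ is reducible.

Section~\ref{sec:an} contains the estimate for periods. Section~\ref{sec:sel} defines the Selmer groups and collects the Galois cohomology. We prove Theorem~\ref{thm:main} in Section~\ref{sec:bound} and Theorem~\ref{thm:mu} in Section~\ref{sec:alg}. An appendix supplies a substitute for Ihara's lemma, needed only in the indefinite case.

\section*{Notation}

We assume $\NI$ from now on. Write $|\cdot|$ for the $p$-adic absolute value, $\chi_K$ for the quadratic character of $K$, and $\gamma$ for a topological generator of $\Gamma$. The primes of $K$ that split completely in $\Ki$ are those that are prime to $p$ and not split over $\Q$. All others are finitely decomposed.

The representation $\rho:\GQ\to\mathrm{GL}(V)$ has cyclotomic determinant, and an arithmetic Frobenius at $q\nmid Np$ has trace $b_q=q^{1-k/2}a_q(f)$. It is absolutely irreducible \cite{Ri1} and pure of weight $-1$ at every prime \cite{Ca2,TSa}. Hence $H^1(L,V)=0$ for $L/\Q_q$ finite and $q\ne p$, and $H^1_f(L,V)=H^1_g(L,V)$ for $L/\Qp$ finite \cite[Corollary 3.8.4]{BK}. We write $V(\psi)$ for $V_\psi$ with $G_K$ acting through $\rho\psi$.

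Fix a complex conjugation $c$ and a basis $e_+,e_-$ of $V$ with $ce_\vep=\vep e_\vep$. Let $e_\pm^*$ be the dual basis, and let $\langle\,,\rangle$ be the alternating form with $\langle e_+,e_-\rangle=1$. The form $(x,y)=\langle x,cy\rangle$ is symmetric, and $(e_\vep,y)=-e^*_{-\vep}(y)$. As $p$ is odd, every stable lattice has the shape $\mathfrak ae_+\oplus\mathfrak be_-$.

For real quantities depending on $\psi$, we write $a\lesssim b$ if $a\leq C_\psi b$, where $C_\psi\to1$ as the order of $\psi$ tends to infinity and $C_\psi$ is independent of all auxiliary primes and lattices. We write $a\approx b$ if $a\lesssim b\lesssim a$. For example, $|\psi(g)-1|\approx1$ for fixed $g\neq1$ in $\Gamma$. A family of $\O_\psi$-modules is \emph{negligible} if it is killed by elements of absolute value $\approx1$.

\section{Toric periods and analytic $\mu$-invariants}\label{sec:an}

\subsection{Quaternionic forms}
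A \emph{datum} $\fB$ consists of a quaternion algebra $B/\Q$ containing $K$, an isomorphism $B_p\cong M_2(\Qp)$ sending $\sqrt{-D}$ to $\mat01{-D}0$, and a compact open subgroup $U^p=\prod_{q\neq p}U_q$ of $G(\mathbf A_f^p)$, where $G=B^\times/\Q^\times$. We require that each $U_q$ contain the maximal compact subgroup of $K_q^\times/\Q_q^\times$, and that for $q\nmid NDp$ it be the image of the units of a maximal order. Put $G_p=\mathrm{PGL}_2(\Qp)$.

If $B$ is definite, let $\cS$ be the profinite set $G(\Q)\backslash G(\mathbf A_f)/U^p$. If $B$ is indefinite, let $X$ be the tower of projective Shimura curves over $\Q$ of levels $U^pU_p$, and let $\Ta$ be the inverse limit of the $p$-adic Tate modules of their Jacobians. These objects carry a right action of $G_p$ and Hecke operators $T_q$ for $q\nmid NDp\cdot\mathrm{disc}(B)$. They also carry an involution $w_\ell$ for each $\ell\nmid NDp$ that ramifies in $B$.

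A \emph{form} on $\fB$, with coefficients in a finite extension $F'/F$, is
\begin{itemize}
\item a continuous function $u:\cS\to F'$, if $B$ is definite;
\item a continuous $\GQ$-homomorphism $u:\Ta\to V\otimes F'$, if $B$ is indefinite;
\end{itemize}
subject in both cases to $u\circ T_q=b_qu$ for all $q$ as above. The group $G_p$ acts by $(gu)(x)=u(xg)$. We write $\|u\|$ for the supremum norm of a function on $\cS$.

Fix a prime $s\equiv1\pmod{8NDp}$, at which all our algebras will be split. Put
$$\eta=T_s-s-1,\qquad\beta=b_s-s-1.$$
Then $\beta\neq0$ by Deligne's bound. The geometric components of $X$ are permuted, via the reduced norm, by a quotient of $(\Z/8NDp)^\times$ of exponent $2$. So for each point $x$ of $X$, the divisor $\eta x$ has degree zero on every component. So does $xg-x$, if $g$ lies in a pro-$p$ subgroup of $G_p$.

Fix a datum $\fB_0$ whose algebra is ramified exactly at the finite primes in $\Sigma$, and such that the Jacquet--Langlands transfer of $\pi$ has a non-zero $U^p$-fixed vector. This is possible by the theorem of Tunnell and Saito \cite{Tu,HSa}: for $q\in\Sigma$, the representation $\pi_q$ is square-integrable and its transfer has a non-zero $K_q^\times$-fixed vector. At split primes one uses the newvector.

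Let $W=\Sym^{k-2}\otimes\det^{1-k/2}$. There is a $G_p$-equivariant injection of $\pi_p\otimes W$ into the space of $F$-valued forms on $\fB_0$, which we regard as an inclusion. In the definite case this is the description of automorphic forms as locally algebraic functions. In the indefinite case it comes from \cite{Ca2} and the map from cohomology with coefficients in $W$ to completed cohomology \cite{Em}. (For $B=M_2(\Q)$ one first gets maps on the homology of the open curves. They factor through $\Ta$, since $\GQ$ acts on the loops around the cusps through an abelian quotient.)

\subsection{Periods and test vectors}
Let $\cG$ be the quotient of $\hat K^\times/K^\times\hat\Q^\times$ by the maximal compact subgroups of $K_q^\times/\Q_q^\times$ for all $q\neq p$. It is the Galois group of an extension $H/K$ which is finite over $\Ki$ and unramified outside $p$, and $c$ acts on it by inversion. Fix a splitting $\cG=\Delta\times\Gamma$ with $\Delta$ finite. For $m\geq1$ put
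$$t_m(a)=1+p^ma\sqrt{-D},\qquad C_m=\{t_m(a):a\in\Zp\}\subset K_p^\times/\Qp^\times.$$
Then $C_1\cong\Zp$ and $C_{m+1}=C_m^p$.

\begin{lemma}\label{lem:delta}
The map $C_1\to\cG$ is injective. Lifts to $\hat K^\times$ of distinct elements of $\Delta$ have $p$-components that are distinct modulo $K^\times\Qp^\times$.
\end{lemma}
\begin{proof}
An element of the kernel comes from an element of $K^\times/\Q^\times$ lying in a compact subgroup at every place. It therefore has finite order, and so is trivial in $C_1$. For the second claim, suppose that $\delta\in\Delta$ has a lift $a\in\hat K^\times/\hat\Q^\times$ with $a_p=1$. Some power $a^n$ equals $zb$, with $z\in K^\times/\Q^\times$ and $b$ in the maximal compact subgroup away from $p$. Looking at $p$ gives $z=1$. Hence $a$ itself lies in that compact subgroup, and $\delta=1$.
\end{proof}

Call $u$ a \emph{$\psi$-vector} if $tu=\psi(t)^{-1}u$ for all $t\in C_1$. The \emph{period} of a $\psi$-vector on a definite datum is
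$$P(u)=\sum_{t\in\cG/C_1}\psi(t)u(t).$$

Put $g_m=\mat{p^m}001$, $n(a)=\mat1a01$ and $J_m=\mat01{-Dp^{2m}}0$. Then
\begin{equation}\label{eq:zoom}
g_m^{-1}t_m(a)g_m=1+aJ_m\longrightarrow n(a)\qquad(m\to\infty).
\end{equation}
Let $y_m\in W$ be the image of $J_m^{k/2-1}$ under a fixed equivariant surjection from $\Sym^{k/2-1}\mathfrak{sl}_2$ to $W$. It is fixed by $g_m^{-1}K_p^\times g_m$, and it converges to a vector $y_\infty\neq0$ fixed by all $n(a)$. Let $v^\circ\in\pi_p$ be the newvector. For large $m$, the vector $g_m(v^\circ\otimes y_m)$ is fixed by $C_m$.

For $\psi$ of large order, $m$ will denote the least integer with $\psi(C_m)=1$. We define a $\psi$-vector on $\fB_0$ by
$$u_\psi=\sum_{t\in C_1/C_m}\psi(t)\,tg_m(v^\circ\otimes y_m).$$
Fix $j\geq1$. If $m\geq2j$, then $\xi(a)=\psi(t_m(a))$ is a faithful character of $p^{-j}\Zp/\Zp$, with values in $F_j=F(\mu_{p^j})$. We say that $\psi$ \emph{induces} $\xi$. Summing first over $C_{m-j}/C_m$ gives
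\begin{equation}\label{eq:two}
u_\psi=\sum_{t\in C_1/C_{m-j}}\psi(t)\,tg_m\Phi_{\xi,m},\qquad
\Phi_{\xi,m}=\sum_{a\in p^{-j}\Zp/\Zp}\xi(a)(1+aJ_m)(v^\circ\otimes y_m).
\end{equation}

\begin{lemma}\label{lem:Phi}
As $m\to\infty$, the forms $\Phi_{\xi,m}$ converge uniformly to a non-zero form $\Phi_\xi$, and $n(a)\Phi_\xi=\xi(a)^{-1}\Phi_\xi$ for $a\in p^{-j}\Zp$.
\end{lemma}
\begin{proof}
By \eqref{eq:zoom} and uniform continuity, the limit is $\bigl(\sum_a\xi(a)n(a)v^\circ\bigr)\otimes y_\infty$. Take the Kirillov model of $\pi_p$ for an additive character $\mathbf e$ of conductor $\Zp$. In it $v^\circ$ is a non-zero constant on $\Zp^\times$, and $n(a)$ acts as multiplication by $\mathbf e(ax)$. There is $x_0\in\Zp^\times$ with $\xi(a)=\mathbf e(-ax_0)$. At $x_0$ the sum has the value $p^jv^\circ(x_0)\neq0$.
\end{proof}

\subsection{A lower bound for periods}
We use the following case of \cite[Theorem 2.9, Corollary 2.10]{CV}.

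\begin{theorem}[Cornut--Vatsal]\label{thm:CV}
Let $B$ be the algebra of a definite datum, and let $U\subset\hat B^\times$ be compact open. Let $R\subset\hat K^\times$ be a finite set whose $p$-components are distinct modulo $K^\times\Qp^\times$. Then the following holds for all large $m$. Let $(x_\delta)_{\delta\in R}$ be a family in $\hat B^\times$ such that, for some $t\in\hat K^\times$, we have $\Nrd(x_\delta)\in\Q_{>0}\Nrd(\delta tg_m)$ for all $\delta$. Then there is $t'\in\hat K^\times$ with $x_\delta=\delta t'g_m$ in $B^\times\backslash\hat B^\times/U$ for all $\delta$.
\end{theorem}

For $m$ large relative to $j$ we have $C_{m-j}\subset\Gamma$, say of index $p^e$. For a function $\Phi$ on $\cS$ put
$$P_{\psi,j}(\Phi)=\sum_{i=0}^{p^e-1}\psi(\gamma)^i\sum_{\delta\in\Delta}\Phi(\delta\gamma^ig_m).$$

\begin{proposition}\label{prop:period}
There are real numbers $\nu_j\to1$ with the following property for all large $j$. Let $\fB$ be a definite datum, and let $q\nmid\mathrm{disc}(B)$ be a prime as in $\NI$. Let $\xi$ be a faithful character of $p^{-j}\Zp/\Zp$, and let $\Phi:\cS\to F_j$ be continuous and non-zero. Suppose that $\Phi\circ T_q\equiv b_q\Phi$ and $n(a)\Phi\equiv\xi(a)^{-1}\Phi$ for $a\in p^{-j}\Zp$, modulo functions of norm at most $|p|\,\|\Phi\|$. Then
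$$|P_{\psi,j}(\Phi)|\geq\nu_j\|\Phi\|$$
for all $\psi$ of sufficiently large order that induce $\xi$.
\end{proposition}
\begin{proof}
Scale so that $\|\Phi\|=1$. The congruences are then modulo $p$, and $\Phi$ modulo $p$ has finite level. Let $\theta(t)=\sum_{\delta\in\Delta}\Phi(\delta tg_m)$ for $t\in\cG$, and let $\omega=\xi(p^{-j})$.

Suppose $|\Phi(x)|=1$. Since $b_q$ is a unit, the same holds at some $T_q$-neighbour of $x$, and there $\chi_K\circ\Nrd$ has the opposite sign. So for each $m$ we can find $x\in\hat B^\times$ and $t\in\hat K^\times$ with $|\Phi(x)|=1$ and $\Nrd(x)\in\Q_{>0}\Nrd(tg_m)$. By Lemma~\ref{lem:delta}, Theorem~\ref{thm:CV} applies to a set of lifts of $\Delta$ containing $1$. Use it for the two families with $x_\delta=\delta tg_m$ for $\delta\neq1$, and $x_1=x$ or $x_1=xn(p^{-j})$. We obtain two values of $\theta$ whose difference is congruent to $(1-\omega^{-1})\Phi(x)$. Hence $\max|\theta|\geq|\omega-1|>|p|$. The function $\theta$ is $\Delta$-invariant. By \eqref{eq:zoom}, for large $m$, it satisfies $\theta(t\,t_m(a))\equiv\xi(a)^{-1}\theta(t)$. Therefore
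$$\max_{0\leq i<p^e}|\theta(\gamma^i)|\geq|\omega-1|.$$

The root of unity $\zeta=\psi(\gamma)$ has order $p^{e+j}$. For large $j$ we have $F_{e+j}=F_j\otimes_{\Qp(\mu_{p^j})}\Qp(\zeta)$ for all $e$. Let $\varpi_j$ be a uniformizer of $F_j$, and let $\mathfrak d_j$ generate the different of $F_j/\Qp(\mu_{p^j})$. The trace dual of $\O_{F_j}[\zeta]$ over $\Zp[\zeta]$ is $\mathfrak d_j^{-1}\O_{F_j}[\zeta]$, and it contains $\O_{F_{e+j}}$. It follows that
$$\Bigl|\sum_{0\le i<p^e}c_i\zeta^i\Bigr|\geq|\varpi_j\mathfrak d_j|\max_i|c_i|\qquad(c_i\in F_j).$$
By Tate \cite[\S3]{Ta}, $|\mathfrak d_j|\to1$. So we may take $\nu_j=|(\omega-1)\varpi_j\mathfrak d_j|$.
\end{proof}

\section{Selmer groups}\label{sec:sel}

\subsection{Local conditions}
Let $S$ be the set of places of $K$ dividing $NDp\infty$. The group $\sel(K,\cA(\psi))$ consists of the classes in $H^1(K_S/K,\cA(\psi))$ that are trivial at each $v\nmid p$ and lie in the image $H^1_f(K_v,\cA(\psi))$ of $H^1_f(K_v,V(\psi))$ at each $v\mid p$.

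Let $K_n$ be the $n$-th layer of $\Ki/K$. A subscript $p$ on a field will indicate a sum over its primes above $p$. In $H^1_f(K_{n,p},V)$, take the sum of the components on which $\Gamma$ acts through characters of order $p^i$ with $i\in\Xi$. Let $\cL^\Xi(A)\subset H^1(K_{\infty,p},A)$ be the union over $n$ of the images of these spaces. It is a divisible $\Lambda$-module, and its corank $d(\Xi)$ does not depend on $T$. The group $\sel^\Xi(\Ki,A)$, respectively $\Sel^\Xi(\Ki,A)$, consists of the classes in $H^1(K_S/\Ki,A)$ that lie in $\cL^\Xi(A)$ at $p$ and are trivial, respectively unramified, at all other places.

\begin{remark}\label{rmk:examples}
For $\Xi=\emptyset$ we get the fine Selmer group. For $\Xi=\Z_{\geq0}$ we get the limit of the Bloch--Kato Selmer groups, which for an elliptic curve is the classical one.

If $f$ is ordinary, with $G_{\Qp}$-stable line $V^+$, then $H^1_f(L,V)$ is the image of $H^1(L,V^+)$ for every finite $L/\Qp$ \cite[\S3.3]{Ne1}. So for $\Xi=\Z_{\geq0}$ the condition $\cL^\Xi(A)$ agrees with Greenberg's ordinary condition up to cofinitely generated $\O$-modules. These affect neither coranks nor $\mu$-invariants, and $d(\Xi)=2$.

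In the supersingular case of \cite{PW}, the plus/minus conditions of \cite{Ko,IP} ask that the components at characters of order $p^i$ vanish for all $i>0$ of one parity. They are therefore of the form $\cL^\Xi(A)$, and $d(\Xi)=2$ by \cite{IP}. Finally, in the setting of \cite{PW}, $t_v(T)$ is the Tamagawa exponent by \cite[Lemma 3.4]{PW}.
\end{remark}

\subsection{Limit cocycles}
Fix a non-principal ultrafilter on the positive integers. The words ``almost all $n$'' and ``$\lim_n$'' refer to it. For a sequence of profinite sets $Y_n$, let $Y^*$ be the ultraproduct. A \emph{limit function} on $Y^*$ is a function $(y_n)\mapsto\lim_n\phi_n(y_n)$, where the $\phi_n$ are continuous and uniformly bounded, with values in a fixed finite-dimensional $p$-adic vector space.

An identity between limit functions holds for all values of its variables if and only if the $\phi_n$ satisfy it modulo $p^{r_n}$, for some integers with $\lim_nr_n=\infty$. We pass freely between these two descriptions. The variables may include Galois elements and the primes $q$ indexing Hecke operators.

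The ultrapower $\GQ^*$ acts on Galois modules through the limit map $\GQ^*\to\GQ$. Let $\cN\subset G_K^*$ be the subgroup acting trivially on $V$ and on $H$. A \emph{limit cocycle} is a limit function $\kappa:G_K^*\to V(\psi)$ which is a cocycle. Its restriction to $\cN$ is an equivariant homomorphism, unchanged by adding a coboundary. Put
$$|\kappa|_\vep=\sup_{\tau\in\cN}|e_\vep^*\kappa(\tau)|.$$
We also view continuous cocycles on $G_K$, with values in $V(\psi)$ or $\cA(\psi)$, as cocycles on $G_K^*$. On $\cA$, the symbol $e^*_\vep$ denotes the projection to the $\vep$-eigenspace of $c$.

A local Galois group has only finitely many continuous cocycles with values in a finite module. Hence, for each $r$, the restrictions of the $\kappa_n$ to $G_{K_v}$ agree modulo $p^r$ for almost all $n$. So $\kappa$ has a localization in $H^1(K_v,V(\psi))$.

\begin{lemma}\label{lem:image}
We have $\O[\rho(G_K)]=\O[\rho(\GQ)]$. There is $g_0\in G_K$ with $\rho(g_0)=1$ and with non-trivial image in $\Gamma$.
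\end{lemma}
\begin{proof}
By $\NI$ some $g\notin G_K$ has unit trace, and $\rho(g)=(\rho(g^2)+\det\rho(g))/\tr\rho(g)$. This gives the first claim. If $g_0$ did not exist, $\Gamma$ would be a quotient of $\rho(G_K)$. The Lie algebra of $\rho(\GQ)$ would then have a quotient on which $\GQ$ acts by $\chi_K$. As $\End(V)$ is semisimple, this would give $V\cong V\otimes\chi_K$, contrary to $\NI$.
\end{proof}

Put $\zeta_0=\psi(g_0)$, so that $|\zeta_0-1|=|\zeta_0^2-1|\approx1$.

\subsection{Kolyvagin primes}
A \emph{Kolyvagin prime} is a sequence $\ell=(\ell_n)$ of primes tending to infinity, with a place of $\bar\Q$ and a Frobenius element above each, such that the resulting element $\Fr_\ell\in\GQ^*$ lies in $c\cN$. Thus almost all $\ell_n$ are inert in $K$, and $p$-adically $\lim_n\ell_n=-1$ and $\lim_nb_{\ell_n}=0$. Two Kolyvagin primes are \emph{distinct} if $\ell_n\neq\ell_n'$ for almost all $n$. Any two that occur together below are equal or distinct.

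Let $\sigma_\ell\in\cN$ be given by inertia elements generating the $\Zp(1)$-quotients of inertia. Put
$$v_\ell\kappa=\kappa(\Fr_\ell^2),\qquad\partial_\ell\kappa=\kappa(\sigma_\ell).$$

\begin{lemma}\label{lem:cheb}
Let $\kappa$ be a limit cocycle, or a continuous cocycle with values in $\cA(\psi)$. Let $M$ be the $\O_\psi$-span of $\kappa(\cN)$.
\begin{enumerate}
\item The module $M$ is $\GQ$-stable, and $(\zeta_0-1)\kappa(g)-(g-1)\kappa(g_0)\in M$ for all $g$.
\item For each sign $\vep$ there is a Kolyvagin prime $\ell$, distinct from any finitely many given ones, such that $\O_\psi\cdot e^*_\vep v_\ell\kappa\supset(\zeta_0^2-1)e_\vep^*M$. This can be achieved for two cocycles at once.
\end{enumerate}
\end{lemma}
\begin{proof}
Stability follows from Lemma~\ref{lem:image}. The element $g_0$ is central in $G_K^*/\cN$, so $\kappa(g_0g)-\kappa(gg_0)\in M$. Expanding this difference gives (1).

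For (2), consider the homomorphism
$$\phi(\tau)=e^*_\vep\kappa\bigl((c\tau)^2\bigr)=e^*_\vep\kappa(\tau)+e^*_\vep\kappa(c\tau c)$$
on $\cN$. Since $g_0$ and $cg_0c$ act as $\zeta_0$ and $\zeta_0^{-1}$, we have
$$\zeta_0\phi(g_0\tau g_0^{-1})-\phi(\tau)=(\zeta_0^2-1)e^*_\vep\kappa(\tau).$$
So the span of $\phi(\cN)$, which is cyclic, contains $(\zeta_0^2-1)e^*_\vep M$. If this span is non-zero, the $\tau$ for which $\phi(\tau)$ fails to generate it form a proper subgroup. A group is not the union of two proper subgroups, so one $\tau=(\tau_n)$ serves for two cocycles. By the Chebotarev density theorem, choose $\ell_n$ with Frobenius $c\tau_n$ on a sufficiently large finite extension depending on $n$.
\end{proof}

\begin{definition}\label{def:type}
Let $I$ be a finite set of pairs $(\ell,\vep)$, where the $\ell$ are distinct Kolyvagin primes and the $\vep$ are signs. A limit cocycle $\kappa$ has \emph{type $I$} if:
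\begin{enumerate}
\item[(a)] modulo $p^{r_n}$, the cocycle $\kappa_n$ is unramified outside $S$ and the $\ell_n$ occurring in $I$;
\item[(b)] its localization at each $v\mid p$ lies in $H^1_f(K_v,V(\psi))$;
\item[(c)] $v_\ell\kappa$ and $\partial_\ell\kappa$ lie in $F_\psi e_\vep$ for each $(\ell,\vep)\in I$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:rec}
Suppose $\kappa$ and $\kappa'$ satisfy \textup{(a)} and \textup{(b)} for sets $I$ and $I'$. With the $\sigma_\ell$ suitably normalized,
$$\sum_\ell\bigl[(\partial_\ell\kappa,v_\ell\kappa')+(v_\ell\kappa,\partial_\ell\kappa')\bigr]=0,$$
where $\ell$ runs over the primes occurring in $I\cup I'$. The same holds in $F_\psi/\O_\psi$ if $\kappa$ takes values in the dual lattice of $\cT$ and $\kappa'\in\sel(K,\cA(\psi))$.
\end{lemma}
\begin{proof}
The cocycle $\kappa''(g)=c\kappa'(cgc)$ has values in the twist by $\psi^{-1}$. Apply global reciprocity to $\kappa\cup\kappa''$ modulo $p^{r_n}$ and take the limit. The terms at $v\mid p$ vanish because the Bloch--Kato conditions are orthogonal. The terms at the other $v\in S$ vanish because $\kappa'$ is locally trivial there.

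At $\ell_n$ the coefficients are a trivial module. So the local term is, up to a unit depending only on $\sigma_\ell$, equal to $\langle\partial_\ell\kappa,v_\ell\kappa''\rangle-\langle v_\ell\kappa,\partial_\ell\kappa''\rangle$. Now $\Fr_\ell\in c\cN$, and $\Fr_\ell$ raises tame inertia to the power $\ell_n$, which tends to $-1$. Hence $v_\ell\kappa''=c\,v_\ell\kappa'$ and $\partial_\ell\kappa''=-c\,\partial_\ell\kappa'$.
\end{proof}

If both cocycles satisfy (c) at the same pair $(\ell,\vep)$, the term at $\ell$ vanishes, because $e_\vep$ is isotropic.

\section{Bounds for Selmer groups}\label{sec:bound}

\subsection{Statement}

\begin{theorem}\label{thm:bound}
For $\psi$ of large order there are stable lattices $\cT_\psi\subset V_\psi$ such that $\Sha(\cT_\psi,\psi)$ is negligible. The corank of $\sel(K,\cA(\psi))$ is then $0$ in the definite case and $1$ in the indefinite case.
\end{theorem}

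This implies Theorem~\ref{thm:main}. Indeed, $\psi$ is residually trivial, so the dual of $H^1(K_S/K,\cA(\psi))$ has a number of generators bounded independently of $\psi$ and $\cT$. A negligible subquotient therefore has $\O$-length $o([\O_\psi:\O])$.

\subsection{Preparations}
An indefinite datum has CM points $x(t)\in X(H)$ for $t\in\cG$. They satisfy $x(t)t'=x(tt')$ for $t'\in C_1$. We choose the fixed point of $K^\times$ in $\mathbf C\setminus\mathbf R$ so that $g\,x(t)=x(gt)$ for $g\in G_K$.

Let $Z$ be a divisor on the tower $X$, of degree zero on each component. We write $\tilde Z$ for a system of $p$-power roots of its class, compatible in the tower. It is unique up to $\Ta$.

Let $\fB$ be a datum, and let $\ell\nmid NDp\cdot\mathrm{disc}(B)$ be a rational prime inert in $K$. Let $\fB'$ be the datum obtained by changing the invariants of $B$ at $\ell$ and $\infty$. Its level away from $\ell$ is transported by a $K$-linear isomorphism of the finite adelic algebras away from $\ell$. For a suitable such isomorphism the following facts hold. They hold at all small levels $U_p$, compatibly with change of level, with $G_p$, and with the operators $T_q$ and $w_q$ for $q\neq\ell$.

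\begin{enumerate}
\item[(G1)] Suppose $B$ is indefinite. Then $X$ has good reduction at $\ell$, and its supersingular locus is $\cS'$. Frobenius acts on this locus as $w_\ell$, and $x(t)$ reduces to $t$.
\item[(G2)] Suppose $B$ is definite. Then $X'$ is a Mumford curve over $K_\ell$ with a regular semistable model. Its dual graph $\mathcal R$ has vertex set $\cS\times\{0,1\}$, and the neighbours of $(x,i)$ are the $(y,1-i)$ with $y\in T_\ell x$. Frobenius and $w_\ell$ induce the same automorphism of $\mathcal R$, which sends $(x,i)$ to $(x,1-i)$. The point $x(t)$ reduces to the component $(t,0)$.
\item[(G3)] In the situation of (G2), the Tate module of $X'$ has a submodule $\Ta^{\rm tor}=H^1(\mathcal R,\Zp)(1)$ with quotient $H_1(\mathcal R,\Zp)$. If $Z$ has degree zero on each component and is supported on $K_\ell$-points, we can choose $\tilde Z$ with $(g-1)\tilde Z\in\Ta^{\rm tor}$ for all $g\in G_{K_\ell}$. Trivialize $\Zp(1)$ by $\sigma_\ell$, and identify cochains with chains by the basis of edges. Then the boundary of $(\sigma_\ell-1)\tilde Z$ is, up to a fixed sign, the reduction of $Z$ modulo the image of the Laplacian.
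\end{enumerate}

For (G1) see \cite[\S11]{Ca1} and \cite[\S3]{CV}. Fact (G2) is the theorem of \v Cerednik--Drinfeld \cite{BC}. Fact (G3) is the uniformization of the Jacobian together with the two descriptions of its component group \cite[Expos\'e IX]{SGA}. See also \cite[\S\S2--4]{Ri2}, \cite[\S\S5, 8]{BD} and, for general level, \cite[\S1]{Ne2}. The points of $\eta x(t)$ are defined over ring class fields of conductor prime to $\ell$, so they are $K_\ell$-rational.

Let $I$ be as in Definition~\ref{def:type}. Consider a sequence of data whose $n$-th algebra is ramified exactly at the finite primes in $\Sigma$ and the $\ell_n$ occurring in $I$. A \emph{limit form of type $I$} is a limit function $u$ on $\cS^*$ or $\Ta^*$ which satisfies the identities defining a form, and also
$$u\circ w_\ell=-\vep u\qquad\text{for }(\ell,\vep)\in I.$$
It is \emph{admissible} if it is a $\psi$-vector and, for some compact open $U_p\subset G_p$, the span of $U_pu$ is a finite sum of copies of $W\otimes F_\psi$. Thus $u_\psi$ is admissible of type $\emptyset$. Linear $G_p$-equivariant maps preserve admissibility. For an indefinite limit form $h$ put $|h|_\vep=\sup|e^*_\vep h|$.

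\subsection{Construction of cohomology classes}
Let $h$ be an indefinite limit form which is a $\psi$-vector, and let $H_i\subset H$ be the fixed field of $C_i$. For $g\in G_{H_1}$ let $t_g$ be its image in $C_1$. Let $Z$ have degree zero on each component and satisfy $gZ=Zt_g$ for all such $g$. Then
$$\kappa_Z(g)=h\bigl(g\tilde Zt_g^{-1}-\tilde Z\bigr)$$
is a cocycle on $G_{H_1}^*$ with values in $V(\psi)$. Define a limit cocycle, up to coboundaries, by
$$\kappa(h)=\beta^{-1}\operatorname{cor}_{H_1/K}\kappa_{\eta x(1)}.$$
For $\tau\in\cN\cap G_H^*$, and in particular for $\tau=\Fr_\ell^2$ and $\tau=\sigma_\ell$, this gives
\begin{equation}\label{eq:value}
\kappa(h)(\tau)=\beta^{-1}\sum_{t\in\cG/C_1}\psi(t)\,h\bigl((\tau-1)\widetilde{\eta x(t)}\bigr).
\end{equation}

The factor $\beta^{-1}$ costs nothing asymptotically. Let $t_0$ generate $C_1$ and put $Z_0=x(t_0)-x(1)$. Computing $\kappa_{\eta Z_0}$ in two ways shows that $(\psi(t_0)^{-1}-1)\kappa(h)$ is cohomologous to $\operatorname{cor}\kappa_{Z_0}$. The latter takes values in the $\O_\psi$-span of the image of $h$. Hence
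\begin{equation}\label{eq:norm}
|\kappa(h)|_\vep\lesssim|h|_\vep.
\end{equation}

Let $h$ be any indefinite limit form of type $I$, and let $\ell$ be a Kolyvagin prime distinct from those in $I$. Using (G1), define a limit function on supersingular points by
$$\red_{\ell,\vep}(h)(x)=\beta^{-1}e^*_\vep h\bigl((\Fr_\ell^2-1)\widetilde{\eta x}\bigr).$$
It is independent of the choice of roots, since $h\circ\Fr_\ell^2=h$.

\begin{proposition}\label{prop:red}
The function $\red_{\ell,\vep}(h)$ is a definite limit form of type $I\cup\{(\ell,-\vep)\}$, and $\red_{\ell,\vep}$ is linear and $G_p$-equivariant. If $h$ is a $\psi$-vector, then
$$\|\red_{\ell,\vep}(h)\|\lesssim|h|_\vep,\qquad P\bigl(\red_{\ell,\vep}(h)\bigr)=e^*_\vep v_\ell\kappa(h).$$
\end{proposition}
\begin{proof}
Write $u=\red_{\ell,\vep}(h)$. The equivariance properties come from (G1). We have $u\circ w_\ell=\vep u$, because $w_\ell$ is Frobenius and $e^*_\vep\circ c=\vep e^*_\vep$. The formula for the period is \eqref{eq:value}. Finally, $xt_0-x$ has degree zero on each component, so
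$$(\psi(t_0)^{-1}-1)u(x)=u(xt_0)-u(x)=e^*_\vep h\bigl((\Fr_\ell^2-1)\widetilde{(xt_0-x)}\bigr).$$
This gives the bound on the norm.
\end{proof}

\begin{proposition}\label{prop:up}
Let $\ell$ be a Kolyvagin prime distinct from those in $I$, and let $\vep$ be a sign. There is a linear $G_p$-equivariant map $\up_{\ell,\vep}$ from definite limit forms of type $I$ to indefinite limit forms of type $I\cup\{(\ell,\vep)\}$, with $|\up_{\ell,\vep}(u)|_\vep\leq\|u\|$. If $u$ is a $\psi$-vector, then
$$e^*_\vep\partial_\ell\kappa\bigl(\up_{\ell,\vep}(u)\bigr)=\pm P(u).$$
\end{proposition}
\begin{proof}
Since $\ell_n+1$ and $b_{\ell_n}$ tend to zero, the function $(x,i)\mapsto(-\vep)^iu_n(x)$ on the vertices of $\mathcal R$ kills the image of the Laplacian modulo $p^{r_n}$. Its composite with the boundary map therefore kills coboundaries, and defines a homomorphism on $\Ta^{\rm tor}$ modulo $p^{r_n}$.

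The operator $w_\ell\Fr_\ell$ acts as $\ell_n$ on $\Ta^{\rm tor}$ and as $1$ on the quotient. Also $\ell_n-1\equiv-2$ is a unit. So $(w_\ell\Fr_\ell-1)/(\ell_n-1)$ is a projector onto $\Ta^{\rm tor}$. It commutes with $\Fr_\ell$, with $G_p$, and with all $T_q$ and $w_q$. Compose with it and take the limit. We obtain a limit homomorphism $\lambda:\Ta^*\to F_\psi$ with $\sup|\lambda|\leq\|u\|$ and
$$\lambda\circ T_q=b_q\lambda,\qquad\lambda\circ w_\ell=-\vep\lambda,\qquad\lambda\circ\Fr_\ell=\vep\lambda.$$

The group $\GQ^*$ acts on the right on the space of all limit homomorphisms $\Ta^*\to F_\psi$ with Hecke eigenvalues $b_q$. By the Eichler--Shimura relation and the Chebotarev density theorem, applied for each $n$, this space is killed by $g^2-\tr\rho(g)\,g+\det\rho(g)$ for every $g\in\GQ^*$. For an absolutely irreducible two-dimensional representation of any group, these elements generate the kernel of the representation on the group algebra \cite{BLR}. So the action factors through $\End(V_\psi)$.

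As $\lambda\cdot\rho(c)=\vep\lambda$, the functional $\lambda\cdot a$, for $a\in\End(V_\psi)$, depends only on $e^*_\vep\circ a$. Hence there is a unique map $h:\Ta^*\to V_\psi$ with $e^*_\vep\circ a\circ h=\lambda\cdot a$ for all $a$. It is a $\GQ^*$-equivariant limit homomorphism with $e^*_\vep h=\lambda$, and it has the same eigenvalues as $\lambda$ under the $T_q$ and $w_q$. Put $\up_{\ell,\vep}(u)=h$. The construction is linear and $G_p$-equivariant.

By (G2) and (G3), $\lambda\bigl((\sigma_\ell-1)\widetilde{\eta x(t)}\bigr)=\pm\beta u(t)$. Now apply \eqref{eq:value}.
\end{proof}

\begin{proposition}\label{prop:local}
If $h$ is an admissible indefinite limit form of type $I\neq\emptyset$, then $\kappa(h)$ has type $I$.
\end{proposition}
\begin{proof}
Condition (a) holds by good reduction. Let $(\ell,\vep)\in I$. By (G3) at $\ell$ and \eqref{eq:value}, both $v_\ell\kappa(h)$ and $\partial_\ell\kappa(h)$ lie in the span of the image of $\Ta^{\rm tor}$ under $h$. Frobenius acts on $\Ta^{\rm tor}$ as $\ell_nw_\ell$, hence on this image as $\vep$. This proves (c).

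For (b), choose a torsion-free $U_p$ such that the span of $U_ph$ is a sum of copies of $W\otimes F_\psi$. Let $E$ be a $U_p$-stable lattice in this span containing $h$. Choose $i$ with $C_i\subset U_p$ and $\psi(C_i)=1$, and put $Z=\eta x(1)$. Membership in $H^1_f=H^1_g$ can be tested after a finite extension and is preserved by corestriction. So it suffices to show that $\kappa_Z$, restricted to $H_i$, gives a de Rham extension at each place above $p$.

The group $U_p$ is topologically finitely generated. Hence the evaluation map $\Ta^*\times E\to V_\psi$ is the limit of Galois and Hecke equivariant maps
$$h_n:\Ta_n\otimes_{\Zp[U_p]}E\longrightarrow\cT/p^{r_n}\cT$$
for some stable lattice $\cT$. Let $X_n$ be the curve of level $U^pU_p$ in the $n$-th tower, taken over $\bar\Q$. It has no cusps, as $I\neq\emptyset$, so the tower is \'etale over it with group $U_p$. Let $\cE$ be the lisse sheaf on $X_n$ attached to $E$, and let $M_n$ be $H_1(X_n,\cE)$ modulo torsion.

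By the Hochschild--Serre spectral sequence, the kernel and cokernel of the map $\Ta_n\otimes_{\Zp[U_p]}E\to H_1(X_n,\cE)$ are subquotients of $H_*(U_p,H_0(X)\otimes E)$. So they are killed by $\eta$. The torsion of $H_1(X_n,\cE)\cong H^1(X_n,\cE(1))$ is a quotient of $H^0(X_n,\cE(1)\otimes\Qp/\Zp)$, and is also killed by $\eta$. Therefore $\beta^3h_n$ factors through a Galois equivariant map $M_n\to\cT/p^{r_n}\cT$.

The zero-cycle $Z\otimes h$ on $X_n$, with coefficients in $\cE$, is $G_{H_i}$-invariant and homologically trivial. Pulling back the relative homology group
$$H_1(X_n,|Z|;\cE)\cong H^1(X_n\setminus|Z|,\cE(1))$$
along it gives an extension $0\to M_n\to E_n\to\O_\psi\to0$. The Kummer map is the connecting map of relative homology. So $\beta^3\kappa_Z$, modulo $p^{r_n}$, is the class of the pushout of $E_n$.

The sheaf $\cE[1/p]$ is de Rham \cite[Theorem 1.2]{LZ}. The de Rham comparison theorem holds for such sheaves on smooth varieties \cite[Theorem 1.1]{DLLZ}. Hence $E_n[1/p]$ is de Rham, with Hodge--Tate weights bounded in terms of $k$. Over $\bar\Q_p$, the constituents of $M_n[1/p]$ are attached to newforms of weight $k$ whose conductor at $p$ is bounded in terms of $U_p$. By \cite{TSa} they have only finitely many inertial types at $p$. A de Rham representation with semistable constituents is semistable. So there is one finite extension $L$ of the given completion of $H_i$ over which $V$ and all the $E_n[1/p]$ are semistable.

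Let $E_\infty$ be the extension of $\O_\psi$ by $\cT$ over $L$ defined by $\beta^3\kappa_Z$. For each $r$, the module $E_\infty/p^r$ is a quotient of $E_n\oplus\cT$ for almost all $n$. The main theorem of \cite{Liu} says that a lattice is semistable if each of its reductions modulo $p^r$ is a quotient of two lattices in a semistable representation with Hodge--Tate weights in a fixed interval. So $E_\infty[1/p]$ is semistable, which proves (b).
\end{proof}

\subsection{A form with large period}

\begin{proposition}\label{prop:start}
For $\psi$ of large order there is an admissible definite limit form $u$, of some type $I_0$, with $\|u\|=1$ and $|P(u)|\approx1$. In the definite case $I_0=\emptyset$. In the indefinite case $I_0$ consists of one pair $(\ell_0,\vep_0)$.
\end{proposition}
\begin{proof}
Fix $j$ large, with $\nu_j>|p|$, and a faithful character $\xi$ of $p^{-j}\Zp/\Zp$. There are finitely many such $\xi$ for each $j$, and $\nu_j\to1$. So it suffices to find $u\neq0$ with $|P(u)|\geq|\zeta_0-1|^2\nu_j\|u\|$ for all $\psi$ of large order inducing $\xi$.

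In the definite case take $u=u_\psi$. By \eqref{eq:two}, $P(u_\psi)=P_{\psi,j}(\Phi_{\xi,m})$ and $\|u_\psi\|\leq\|\Phi_{\xi,m}\|$. For large $m$ we have $\|\Phi_{\xi,m}-\Phi_\xi\|\leq|p|\,\|\Phi_\xi\|$ by Lemma~\ref{lem:Phi}. Proposition~\ref{prop:period}, applied to $\Phi_\xi$, finishes this case.

In the indefinite case, for a form $h$ on $\fB_0$ put
$$\|h\|'=\sup_{\ell,\vep}\|\red_{\ell,\vep}(h)\|.$$
This is a $G_p$-invariant ultrametric seminorm, and it is continuous for uniform convergence. By Proposition~\ref{prop:ihara}, $\alpha=\|\Phi_\xi\|'$ is non-zero. For large $m$, \eqref{eq:two} gives $\|u_\psi\|'\leq\|\Phi_{\xi,m}\|'=\alpha$.

All the forms $\Phi_\xi$, $\Phi_{\xi,m}$ and $u_\psi$ take values in scalar extensions of one stable lattice $T$. Choose $r$ with $|e^*_\pm(p^rT)|\leq|p\beta|\alpha$. The supremum defining $\alpha$ is attained, say at $(\ell,\vep)$. So there is a single rational prime $l=\ell_n$, whose Frobenius $\Fr_l$ acts as $c$ on $K$ and on $T/p^rT$, such that the function
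$$x\longmapsto\beta^{-1}e^*_\vep\Phi_\xi\bigl((\Fr_l^2-1)\widetilde{\eta x}\bigr)$$
on the supersingular points at $l$ has norm $\alpha$. This function is well defined modulo elements of absolute value at most $|p|\alpha$. The prime $l$ does not depend on $\psi$.

Apply Proposition~\ref{prop:period} to a locally constant lift of this function. The cocycle $\beta\kappa(u_\psi)$ is integral for $T$, and the analogue of \eqref{eq:value} holds for it at $\Fr_l^2$ modulo $p^rT$. Together with \eqref{eq:two}, this gives
$$\bigl|e^*_\vep\kappa(u_\psi)(\Fr_l^2)\bigr|\geq\nu_j\alpha$$
for $\psi$ of large order. We may assume $|\zeta_0-1|\nu_j>|p|$. Since $\Fr_l^2$ acts trivially on $H$ and on $T/p^rT$, Lemma~\ref{lem:cheb}(1) shows that $|\kappa(u_\psi)|_\vep\geq|\zeta_0-1|\nu_j\alpha$. By Lemma~\ref{lem:cheb}(2) there is a Kolyvagin prime $\ell_0$ with
$$|e^*_\vep v_{\ell_0}\kappa(u_\psi)|\geq|\zeta_0-1|^2\nu_j\alpha.$$
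Take $u=\red_{\ell_0,\vep}(u_\psi)$ and $\vep_0=-\vep$. Then $\|u\|\leq\alpha$, and the left side above is $|P(u)|$ by Proposition~\ref{prop:red}.
\end{proof}

\subsection{Euler system arguments}
We now prove Theorem~\ref{thm:bound}. Let $u$ and $I_0$ be as in Proposition~\ref{prop:start}. All further Kolyvagin primes are taken distinct from $\ell_0$. Put
$$z_{\ell,\vep}=\kappa\bigl(\up_{\ell,\vep}(u)\bigr).$$
By \eqref{eq:norm} and Propositions~\ref{prop:up} and~\ref{prop:local}, this cocycle has type $I_0\cup\{(\ell,\vep)\}$, and
\begin{equation}\label{eq:z}
|z_{\ell,\vep}|_\vep\approx|e^*_\vep\partial_\ell z_{\ell,\vep}|\approx1.
\end{equation}
For fixed $\vep$, the $\O_\psi$-span of all the $z_{\ell,\vep}(\cN)$ is stable and non-zero, and $e^*_\vep$ is bounded on it. As $V_\psi$ is irreducible, it is a lattice. So the suprema
$$\alpha_+=\sup_\ell|z_{\ell,+}|_-,\qquad\alpha_-=\sup_\ell|z_{\ell,-}|_+$$
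are finite, non-zero and attained. The next lemma lets us fit both families into one lattice.

\begin{lemma}\label{lem:four}
We have $\alpha_+\alpha_-\lesssim1$.
\end{lemma}
\begin{proof}
We choose four distinct primes $\ell_1,\dots,\ell_4$, and abbreviate $v_{\ell_i},\partial_{\ell_i}$ to $v_i,\partial_i$.

Choose $\ell_1$ so that $z_1=z_{\ell_1,+}$ has $|z_1|_-=\alpha_+$. Choose $\ell'$ with $|z_{\ell',-}|_+=\alpha_-$. By Lemma~\ref{lem:cheb}, choose $\ell_4$ distinct from $\ell_1$ and $\ell'$ with $|e^*_+v_4z_{\ell',-}|\approx\alpha_-$. Put $z_4=z_{\ell_4,-}$. Lemma~\ref{lem:rec} for $z_{\ell',-}$ and $z_4$ shows that $|z_4|_+\approx\alpha_-$. By Lemma~\ref{lem:cheb} again, choose new primes $\ell_2$ and $\ell_3$ with
$$|e^*_+v_2z_1|\approx1,\qquad|e^*_+v_2z_4|\approx\alpha_-,\qquad|e^*_-v_3z_1|\approx\alpha_+.$$

Put
$$u'=\red_{\ell_2,+}\bigl(\up_{\ell_1,+}(u)\bigr),\qquad y=\kappa\bigl(\up_{\ell_3,+}(u')\bigr).$$
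By Proposition~\ref{prop:red}, $\|u'\|\lesssim1$ and $|P(u')|=|e^*_+v_2z_1|\approx1$. So $y$ has type $I_0\cup\{(\ell_1,+),(\ell_2,-),(\ell_3,+)\}$, and $|y|_+\lesssim1$. Write
$$\partial_1y=x_1e_+,\qquad\partial_2y=x_2e_-,\qquad\partial_3y=x_3e_+.$$
Then $|x_1|\leq|y|_+\lesssim1$ and $|x_3|=|P(u')|\approx1$.

Apply Lemma~\ref{lem:rec} to $y$ and $z_1$. Only $\ell_2$ and $\ell_3$ contribute, so
$$x_2\,e^*_+v_2z_1+x_3\,e^*_-v_3z_1=0.$$
Thus $|x_2|\approx\alpha_+$. Now apply it to $y$ and $z_4$:
$$x_1\,e^*_-v_1z_4+x_2\,e^*_+v_2z_4+x_3\,e^*_-v_3z_4+(e^*_+v_4y)(e^*_-\partial_4z_4)=0.$$
The second term has absolute value $\approx\alpha_+\alpha_-$. The other three are $\lesssim1$, by \eqref{eq:z} and the bound on $|y|_+$.
\end{proof}

Let $\cT'=\mathfrak ae_+\oplus\mathfrak be_-$ be the span of all the $z_{\ell,+}(\cN)$. Thus $|\mathfrak a|\approx1$ and $|\mathfrak b|=\alpha_+$. Choose $b\in F_\psi$ with $|b|=\min(\alpha_+,|\mathfrak a|/\alpha_-)$. By Lemma~\ref{lem:four}, $|b|\approx|\mathfrak b|$. All the cocycles $z_{\ell,+}$ and $bz_{\ell,-}$ map $\cN$ into $\cT'$.

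Multiply them by $\zeta_0-1$ and use Lemma~\ref{lem:cheb}(1). For each $(\ell,\vep)$ we obtain a $\cT'$-valued cocycle $z'_{\ell,\vep}$ of type $I_0\cup\{(\ell,\vep)\}$. The vector $\partial_\ell z'_{\ell,\vep}$ is a generator of the $\vep$-eigenspace of $\cT'$ times a scalar of absolute value $\approx1$. Let $\cT_\psi$ be the dual lattice of $\cT'$, and let $\cA=V_\psi/\cT_\psi$.

In the definite case let $\sel'=\sel(K,\cA(\psi))$. In the indefinite case let $\sel'$ be the kernel of $e^*_{-\vep_0}v_{\ell_0}$ on this group. Take $\kappa\in\sel'$, and pair it with $z'_{\ell,\vep}$ by Lemma~\ref{lem:rec}. Only $\ell$ contributes, so $(\partial_\ell z'_{\ell,\vep},v_\ell\kappa)=0$. Hence $v_\ell\kappa$ is killed by an element of absolute value $\approx1$, independent of $\ell$ and $\kappa$. By Lemma~\ref{lem:cheb}(2) the same is true of $\kappa(\cN)$. By Lemma~\ref{lem:cheb}(1) it is true of the class of $\kappa$. So $\sel'$ is negligible, and the definite case is proved.

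In the indefinite case, $\sel(K,\cA(\psi))/\sel'$ embeds in $F_\psi/\O_\psi$. It remains to show that $\sel(K,\cA(\psi))$ is infinite, for then its corank is one and $\Sha(\cT_\psi,\psi)$ is a quotient of $\sel'$.

Suppose it is finite. By conjugation, the Selmer groups for $\psi^{-1}$ are finite too. Apply Poitou--Tate duality to $\cT'(\psi)/p^{r_n}$, with the local condition relaxed at the $n$-th member of $\ell_0$. The map to the singular quotient at that prime has cokernel killed by a power $p^C$ independent of $n$. So there is a limit cocycle $y$ satisfying (a) and (b) for $I_0$, with $\partial_{\ell_0}y=p^Ce_{\vep_0}$. Pairing $y$ with itself gives $v_{\ell_0}y\in F_\psi e_{\vep_0}$, so $y$ has type $I_0$. Pairing $y$ with $z_{\ell,\pm}$ then gives $v_\ell y=0$ for all $\ell$ distinct from $\ell_0$. By Lemma~\ref{lem:cheb}(2), $y(\cN)=0$. This contradicts $\partial_{\ell_0}y\neq0$, and Theorem~\ref{thm:bound} follows. \qed

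\section{Algebraic $\mu$-invariants}\label{sec:alg}

We deduce Theorem~\ref{thm:mu}. Assume that $(f,K)$ is definite or that $d(\Xi)=2$. Let $r_\Xi$ be $\max(d(\Xi)-2,0)$ in the definite case and $1$ in the indefinite case. If $\Xi$ is infinite, we use only characters $\psi$ of order $p^i$ with $i\in\Xi$. Let $\cA=V_\psi/\cT_\psi$, with $\cT_\psi$ as in Theorem~\ref{thm:bound}.

\begin{lemma}\label{lem:split}
As an $\O[\GQ]$-module, $\cT_\psi$ is a direct sum of $[\O_\psi:\O]$ stable lattices of $V$.
\end{lemma}
\begin{proof}
Write $\cT_\psi=\mathfrak ae_+\oplus\mathfrak be_-$. By the theory of elementary divisors, there is an $F$-basis $(x_i)$ of $F_\psi$ adapted to both $\O$-lattices $\mathfrak a$ and $\mathfrak b$. Then $\cT_\psi=\bigoplus_i(\cT_\psi\cap Vx_i)$.
\end{proof}

Since $V$ is irreducible, it has only finitely many stable lattices up to scaling. With Lemma~\ref{lem:split}, this makes the estimates below uniform in $\cT_\psi$.

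\begin{proposition}\label{prop:control}
For $\psi$ of large order, $\sel^\Xi(\Ki,\cA)(\psi)^\Gamma$ has $\O_\psi$-corank $r_\Xi$. Its quotient by its divisible part has $\O$-length $o([\O_\psi:\O])$.
\end{proposition}
\begin{proof}
Let $Y$ be the preimage of this group in $H^1(K_S/K,\cA(\psi))$. Since $\Gamma$ has cohomological dimension one, $Y$ maps onto it. The kernel is killed by $\zeta_0-1$. So it suffices to show that $Y$ has corank $r_\Xi$ and that $Y/Y_{\rm div}$ is negligible. The group $Y$ is defined by local conditions $Y_v$ for $v\nmid p$, and $Y_p$, namely the preimages of the conditions over $\Ki$.

The kernel of local restriction at $v\in S$ is zero if $v$ splits completely in $\Ki$. Otherwise let $g\in G_{K_v}$ generate the decomposition group in $\Gamma$. The kernel is then killed by the value at $\psi(g)^{-1}$ of the characteristic polynomial of $\rho(g)$. This polynomial is fixed, integral and monic, so the kernel is negligible. In particular $Y_v$ is negligible for $v\nmid p$.

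Let $M$ be the dual of $\cL^\Xi(\cA)$. The dual of $\cL^\Xi(\cA)(\psi)^\Gamma$ is $M/(\gamma-\zeta)M$, where $\zeta$ is a root of unity of the same order as $\psi$. For each stable lattice of $V$, the dual of $\cL^\Xi(A)$ has no $\O$-torsion. It is therefore free after localizing at the height one prime of $\Lambda$ containing $p$. So there is a non-zero $Q\in\Lambda$ with $\mu(Q)=0$, independent of $\psi$, such that multiplication by $Q$ on $M$ factors through a free $\Lambda$-module.

It follows that $Q$ kills every finite $\Lambda$-submodule of $M/p^nM$. By the snake lemma, the $p^n$-torsion of $M/(\gamma-\zeta)M$ is a quotient of the finite module $(M/p^nM)[\gamma-\zeta]$. So it is killed by the value of $Q$ at $\gamma=\zeta$, which has absolute value $\approx1$. Thus $Y_p/(Y_p)_{\rm div}$ is negligible, and $Y_p$ has corank $d(\Xi)$ for $\psi$ of large order.

Up to a negligible error we may therefore replace $Y$ by its subgroup $Y'$ with local conditions $(Y_p)_{\rm div}$ at $p$ and zero elsewhere. If $\Xi$ is finite, then $d(\Xi)=0$ and $Y'\subset\sel(K,\cA(\psi))$, and Theorem~\ref{thm:bound} applies.

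If $\Xi$ is infinite, then $(Y_p)_{\rm div}$ contains $H^1_f(K_p,\cA(\psi))$, which has corank two. When $d(\Xi)=2$ we get $Y'=\sel(K,\cA(\psi))$, and Theorem~\ref{thm:bound} applies again. In the remaining, definite, case consider
$$0\to\sel(K,\cA(\psi))\to Y'\to(Y_p)_{\rm div}/H^1_f(K_p,\cA(\psi)).$$
The dual Selmer group is finite. By Poitou--Tate duality the last map has finite cokernel, and hence is surjective. So $Y'$ has corank $d(\Xi)-2$, and $Y'/Y'_{\rm div}$ is a quotient of the negligible group $\sel(K,\cA(\psi))$.
\end{proof}

\begin{proposition}\label{prop:greenberg}
In the definite case, for infinite $\Xi$ and every stable lattice $T$, the sequence
$$0\to\sel^\Xi(\Ki,A)\to\Sel^\Xi(\Ki,A)\to\bigoplus_v\operatorname{Maps}_{\rm cts}\bigl(\Gamma,H^1_{\rm ur}(K_v,A)\bigr)\to0$$
is exact. Here $v$ runs over the same primes as in Theorem~\ref{thm:mu}.
\end{proposition}
\begin{proof}
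Unramified classes over $\Ki$ are trivial at finitely decomposed primes $v\nmid p$. They are also trivial at primes $v\nmid Np$, by purity. So only surjectivity needs proof.

Let $T'$ be the dual lattice of $T$. By Poitou--Tate duality, the dual of the cokernel is a quotient of a submodule of
$$H^1_{\rm Iw}=\varprojlim_n H^1(K_S/K_n,T')$$
whose elements are orthogonal to $\cL^\Xi(A)$ at $p$. Such an element specializes into the Bloch--Kato Selmer group of $V(\psi)$ whenever $\psi$ has order $p^i$ with $i\in\Xi$. By Theorem~\ref{thm:bound}, infinitely many of its specializations vanish, so it is $\Lambda$-torsion. But $H^1_{\rm Iw}$ is torsion-free, because $H^0(\Ki,V)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
Let $\mathcal X$ be the dual of $\sel^\Xi(\Ki,\cA)$, a module over $\O_\psi[[\Gamma]]$. The dual of the group in Proposition~\ref{prop:control} is $\mathcal X/(\gamma-\zeta)\mathcal X$. By Lemma~\ref{lem:split}, $\mathcal X$ is, as a $\Lambda$-module, a sum of $[\O_\psi:\O]$ modules from the finite list of duals of the groups $\sel^\Xi(\Ki,A)$.

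So for $\psi$ of large order, $\mathcal X_{\rm tors}/(\gamma-\zeta)$ is finite. The $\O_\psi$-rank of $\mathcal X/(\gamma-\zeta)$ is then the common $\Lambda$-corank of the groups $\sel^\Xi(\Ki,A)$. This corank is therefore $r_\Xi$.

The finite module $\mathcal X_{\rm tors}/(\gamma-\zeta)$ injects into $\mathcal X/(\gamma-\zeta)$. Its $\O_\psi$-length is at least the valuation at $\gamma=\zeta$ of a characteristic power series of $\mathcal X_{\rm tors}$. So its $\O$-length is at least the $\mu$-invariant of $\mathcal X$ over $\Lambda$. Proposition~\ref{prop:control} now gives
$$[\O_\psi:\O]\cdot\min_T\mu\bigl(\sel^\Xi(\Ki,A)\bigr)=o([\O_\psi:\O]).$$
Hence the minimum is zero. Finally, the dual of the last term in Proposition~\ref{prop:greenberg} is a torsion module with $\mu$-invariant $\sum_vt_v(T)$. This gives the formula for $\Sel^\Xi$.
\end{proof}

\appendix

\section{Non-vanishing on supersingular points}

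\begin{proposition}\label{prop:ihara}
Suppose that $\fB_0$ is indefinite, and let $h$ be a non-zero form on it. Then $\red_{\ell,\vep}(h)\neq0$ for some Kolyvagin prime $\ell$ and some sign $\vep$.
\end{proposition}

\begin{proof}
Let $T$ be a stable lattice containing the image of $h$. Suppose that all the $\red_{\ell,\vep}(h)$ vanish. We will find $C$ such that $p^C\beta h\equiv0$ modulo $p^rT$ for every $r$, which is absurd.

Let $G'\subset\GQ$ be the closed normal subgroup generated by the products of two complex conjugations. Let $K'$ be an imaginary quadratic field by which $f$ does not have complex multiplication, so that $\rho|_{G_{K'}}$ is absolutely irreducible. We claim that the normal subgroup $[G',G_{K'}]$ of $\GQ$ has no non-zero invariants in $V$. Otherwise it acts trivially, and $\rho(G')$ consists of scalars. Then $\rho(c)$ is an isomorphism $V\cong V\otimes\chi$ for an even character $\chi$ with $\chi^2=1$. Since $\rho(c)$ is not scalar, $\chi\neq1$. But a form of weight at least two has no such self-twist \cite{Ri1}. This proves the claim.

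There are only finitely many possibilities for $\rho(G_{K'})$. So one power $p^C$ kills the invariants of $[G',G_{K'}]$ in $T/p^rT$, for all $r$ and all such $K'$.

Fix $r$. Modulo $p^r$, the map $h$ comes from a Galois and $\eta$-equivariant map on the Tate module of the Jacobian $J$ of one curve $X_0$ in the tower. Our assumption gives a finite Galois extension $L/\Q$, unramified outside $NDp$ and splitting $T/p^rT$, with the following property. At every place of large residue characteristic whose Frobenius $\Fr$ acts on $L$ as a complex conjugation,
\begin{equation}\label{eq:ss}
h\bigl((\Fr^2-1)\widetilde{\eta x}\bigr)\equiv0\pmod{p^r}\qquad\text{for all supersingular $x$.}
\end{equation}
Indeed, counterexamples for larger and larger $L$ could be conjugated to form a Kolyvagin prime at which some $\red_{\ell,\vep}(h)$ is non-zero.

Let $x\in X_0(\bar\Q)$ have complex multiplication by a field $K'$ as above. The field $K'(x)$ lies in a ring class field, so $L'=L\cdot K'(x)$ is Galois over $\Q$. Consider the homomorphism
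$$\phi_x:G_{L'}\to T/p^rT,\qquad\phi_x(\tau)=h\bigl((\tau-1)\widetilde{\eta x}\bigr).$$
Let $c'$ be a complex conjugation and $\tau\in G_{L'}$. A place with Frobenius close to $c'\tau$ is inert in $K'$, so $x$ is supersingular there. By the Chebotarev density theorem and \eqref{eq:ss}, $\phi_x(c'\tau c')=-\phi_x(\tau)$. Hence $\phi_x$ is invariant under conjugation by $G'$.

An element $g$ of $[G',G_{K'}]$ lies in $G'$. It also fixes $x$, because $G'\subset G_{K'}$ and $K'(x)/K'$ is abelian. So $\phi_x(\tau)=\phi_x(g\tau g^{-1})=\rho(g)\phi_x(\tau)$. We conclude that
\begin{equation}\label{eq:cm}
p^C\phi_x=0.
\end{equation}

Now fix a prime $q\nmid NDps$, inert in the field of complex multiplication of $f$ if there is one, and a place of $\bar\Q$ above it. Let $\varphi$ be a positive power of Frobenius at this place which acts trivially on $L$ and on the components of $X_0$. Let $\mathbf F$ be the corresponding finite field. By Lang's theorem, the map $Z\mapsto(\varphi-1)\tilde Z$ identifies $J(\mathbf F)\otimes\Zp$ with $\Ta_p(J)/(\varphi-1)$. The map $h$ modulo $p^r$ factors through this quotient. Every class in $J(\mathbf F)$ is represented by a divisor supported on ordinary, non-cuspidal closed points.

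Take such a closed point, of degree $d$ over $\mathbf F$, and let $x$ be the Serre--Tate canonical lift of a geometric point above it. Then $x$ has complex multiplication by a field $K'$ in which $q$ splits. So $f$ does not have complex multiplication by $K'$. The canonical lift commutes with Frobenius, so $\varphi^d\in G_{L'}$. Apply $\eta$ to the closed point. The image of the resulting class under $h$ is
$$h\Bigl((\varphi-1)\sum_{0\le i<d}\varphi^i\widetilde{\eta x}\Bigr)=\phi_x(\varphi^d),$$
which is killed by $p^C$ by \eqref{eq:cm}. Therefore $p^C\beta h=p^Ch\circ\eta$ vanishes modulo $p^r$.
\end{proof}

\end{document}
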